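\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\bH}{\mathbf H}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\mean}{\mathfrak m}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\RHom}{RHom}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Contractible closed geodesics]{Infinitely many contractible closed geodesics on non-aspherical manifolds with linear fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

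\begin{document}
\begin{abstract}
Let $M$ be a closed manifold which is not aspherical and whose fundamental group has a complex linear representation with infinite image. We prove that every Finsler metric on $M$ has infinitely many geometrically distinct contractible closed geodesics. Neither reversibility nor nondegeneracy is assumed. Together with the recent theorem for finite fundamental groups, this gives the same conclusion for every Riemannian metric on a closed non-aspherical manifold with linear fundamental group. The proof uses no uniform filling estimate. Finiteness of the set of geodesics forces equivariant Morse theory to be perfect on long intervals of lengths. The loop product shows that this cannot happen on an infinite cover.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The problem beyond finite fundamental groups}

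The minimax argument of Birkhoff and Lyusternik--Fet turns any nonzero higher homotopy group of a closed manifold into a contractible closed geodesic. We ask whether the same hypothesis gives infinitely many. Closed geodesics are nonconstant, and they are \emph{geometrically distinct} when their images differ.

For a finite fundamental group this is the classical closed geodesic problem. The theorems of Gromoll--Meyer~\cite{GM} and Vigu\'e-Poirrier--Sullivan~\cite{VPS} reduce it to manifolds with singly generated rational cohomology. For Riemannian metrics it has now been solved on spheres by OpenAI~\cite{OAI}, on the compact rank-one symmetric spaces by Chen, Deng and Zhang~\cite{CDZ1}, and in general by those authors~\cite{CDZ2} and by Wang~\cite{W}. These proofs need loop reversal, because Katok's Finsler spheres~\cite{Kat} have only finitely many closed geodesics.

For infinite fundamental groups, results such as that of Bangert--Hingston~\cite{BH} find their geodesics in nontrivial free homotopy classes. In the trivial class one can use growth of loop homology, as Paternain and Petean do for connected sums~\cite{PP}. There is no such growth on $S^k\times N$ with $N$ aspherical.

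\subsection{The main statement}

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected manifold which is not aspherical. Suppose that some homomorphism $\pi_1(M)\to GL_r(\mathbb C)$ has infinite image. Then every smooth Finsler metric on $M$ has infinitely many geometrically distinct contractible closed geodesics.
\end{theorem}

The theorem applies to every non-aspherical manifold which has a finite cover with positive first Betti number, and to the product of $S^k$, $k\ge2$, with any closed hyperbolic manifold. Nonpositively curved manifolds show that the first hypothesis cannot be omitted. Katok's examples show the same for the second.

\begin{corollary}\label{cor:main}
Let $M$ be closed, connected and not aspherical. If $\pi_1(M)$ is linear over $\mathbb C$, or if $\dim M\le4$, then every Riemannian metric on $M$ has infinitely many geometrically distinct contractible closed geodesics. If moreover $\pi_1(M)$ is infinite, so does every Finsler metric.
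\end{corollary}

\subsection{Relation to earlier work and scope of the contribution}

The starting point is the comparison of a sublevel with its double in~\cite{OAI,CDZ1}. Playing a Smith inequality against a bounded barcode goes back to Shelukhin~\cite{Sh} and, for Reeb flows, to \c{C}ineli--Ginzburg--G\"urel~\cite{CGG}. The use of a large prime, and of torsion in circle-equivariant cohomology, appears in~\cite{CDZ2,W}.

The papers~\cite{OAI,CDZ1,CDZ2,W} rest on a uniform filling estimate, proved by cutting loops in a closed simply connected manifold. We have no such estimate. Classes which eventually vanish may live for a time proportional to their degree, and the argument must include them.

Twisting loop homology to make it vanish was done for degree-two classes in~\cite{AFO}. Lemma~\ref{lem:finite} is in the spirit of Gromov's theorems on large fibres~\cite{Gro}. Lemma~\ref{lem:levels} is a homological form of Bangert's device of moving loops one at a time~\cite{BK}. The operation in Lemma~\ref{lem:operators} is modelled on equivariant power operations, as in~\cite{SZ}. The results of~\cite{CDZ2,W} enter only in the finite case of Corollary~\ref{cor:main}.

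We do not settle the closed geodesic problem for all manifolds. Aspherical manifolds are not treated. Nor, in dimensions above four, are infinite fundamental groups whose complex linear images are all finite.

\subsection{Loop spaces and coefficients}

Passing to a double cover, we take $M$ oriented. Put $n=\dim M$ and $\Gamma=\pi_1(M)$, and let $F$ be the universal cover. Let $\Lambda$ and $\Omega$ be the spaces of free and based $H^1$ loops in $F$. Then $Y=\Lambda/\Gamma$ is the space of contractible loops in $M$. We also use
\[
 X=(\Lambda\times F)/\Gamma,\qquad Z=(F\times F)/\Gamma .
\]
A superscript $a$ means that the loop has length less than $a$. These sublevels are weakly equivalent to those of the square root of the energy, by reparametrization.

A \emph{local system} is a local system of chain complexes in the derived sense. It has \emph{finite rank} if its stalks have finite-dimensional total homology. Shifts $[j]$ and truncations $\tau_{\le j}$ are homological. Rotation of loops defines the operator $\Delta$, and $U$ generates $H^2(BS^1)$. The transgression of $\eta\in H^k(F)$ is $\tau(\eta)=\Delta\ev^*\eta\in H^{k-1}(\Lambda)$.

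\subsection{The mechanism of the proof}

Assume that there are finitely many contractible closed geodesics. Section~\ref{sec:cover} shows that $F$ has singly generated rational cohomology. Section~\ref{sec:obstruction} constructs a non-nilpotent class for the loop product. If equivariant Morse theory were perfect near the level of a high power of this class, that power would lift with compact support to an infinite cover. We show that this would make it nilpotent near its critical level.

Sections~\ref{sec:even} and~\ref{sec:odd} prove that perfect intervals nevertheless exist. In each we find a bounded count of classes which, on average, does not decrease when the level is multiplied by $p$, and which increases where perfection fails. Linearity supplies a skew field over which classes on the infinite cover can be counted.

\section{Morse theory under the finiteness assumption}\label{sec:morse}

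Through Section~\ref{sec:odd} we assume that $\Gamma$ is infinite, that $F$ is not contractible, and that
\begin{equation}\label{eq:finite}
 \text{there are finitely many images of contractible closed geodesics.}
\end{equation}
These assumptions pass to finite covers. Up to a shift of parameter, the prime closed geodesics of $F$ are the translates of finitely many $c_i$. The stabilizer $\Gamma_i$ of the circle $S^1c_i$ is finite. Minimizing length shows that every element of finite order is conjugate into some $\Gamma_i$.

Let $\ell_i$ be the length of $c_i$ and $\sigma_i\ell_i$ its mean index. We call $\sigma_i$ a \emph{slope} and the numbers $m\ell_i$ \emph{events}. Unless otherwise stated, levels are not events. We use the following standard facts~\cite{Bott,GM}; for Finsler metrics see~\cite{Rad,BL}.
\begin{enumerate}
\item The relative homology across an event is the sum of the local homology groups of its critical circles. Over any field the local homology of $S^1c_i^m$ has bounded dimension and lies in degrees within $3n$ of $\sigma_im\ell_i$.
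\item An iteration which preserves index and nullity induces an isomorphism of local homology. If $\sigma_i=0$, all iterates of $c_i$ have index zero.
\item For each prime $p$, geodesic polygons model $Y^a$ by a finite $C_p$-complex.
\end{enumerate}
Suppose that $p$ divides no $|\Gamma_i|$. Iteration then identifies $Y^a$ with the $C_p$-fixed set of $Y^{pa}$, and likewise for $X$. For a complex $V$ of $\Fp\Gamma$-modules, a critical circle contributes to $H_*(Y;V)$ the $\Gamma_i$-coinvariants of the tensor product of its local homology with $H_*(V)$.

\begin{lemma}\label{lem:zero}
Circles of slope zero have zero local homology. Hence there is $C$ such that $H_j(\Lambda,\Lambda^a;\Z)=0$ for $a>C(j+1)$.
\end{lemma}
\begin{proof}
We follow Bangert and Klingenberg. Their result~\cite[Theorem~2]{BK} says that, given a class in $H_*(\Lambda,\Lambda^a)$ and finitely many integers greater than one, some $m$ divisible by none of them makes the $m$th iterate of the class zero in $H_*(\Lambda,\Lambda^{ma})$. The proof only cuts and concatenates loops in a compact family, so it applies to $F$ and to Finsler metrics.

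Fix a field. Among circles of slope zero, choose one with nonzero local homology in the largest possible degree $q$, and let $a$ be its length. Its nullity is preserved by every iteration avoiding finitely many divisors. Choose $m$ as above and multiply it by a large prime. The iterated local class is nonzero, and it vanishes in $H_q(\Lambda,\Lambda^{ma})$. So a longer circle has local homology in degree $q+1$. For large $m$ that circle has slope zero, contrary to the choice of $q$.
\end{proof}

\section{The topology of the universal cover}\label{sec:cover}

This section replaces the reduction of Gromoll--Meyer and Vigu\'e-Poirrier--Sullivan. The new difficulty is that homology of $\Lambda$ can disappear on passing to $Y$. No linearity is needed here.

\begin{proposition}\label{prop:cover}
There are an integer $N$, a finite simply connected complex $F_0$, and a map $F_0\to F$ inducing an isomorphism on homology over $\Z[1/N]$. Moreover $H^*(F;\Q)=\Q[x]/(x^{m+1})$ with $m\ge1$.
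\end{proposition}

The proposition follows from the next three lemmas. Write $\mathcal A$ for the local system on $M$ of chains on the fibres $\Omega$ of $\ev:Y\to M$.

\subsection{Finiteness of homology}

\begin{lemma}\label{lem:finite}
For every prime field $K$, the space $H_*(F;K)$ is finite dimensional.
\end{lemma}
\begin{proof}
Otherwise let $k$ be least with $\dim H_k(F)=\infty$. By the Serre spectral sequence, the suspension $H_{k-1}(\Omega)\to H_k(F)$ has image of finite codimension. Choose $a$ with $H_j(\Lambda,\Lambda^a)=0$ for $j\le(n+1)k$. Cover $F$ by open sets $U_0,\dots,U_n$ whose components have bounded diameter. The loops of $\Lambda^a$ based in a component $C$ lie in a translate $F_C$ of a fixed finite complex. Let $b$ be the $k$th Betti number of that complex.

Choose $u_{s,i}\in H_{k-1}(\Omega)$, for $0\le s\le n$ and $0\le i\le b$, with independent suspensions. We may take each to be represented by a cycle of minimal support, so that its support has one-dimensional $H_{k-1}$. Let $\eta_{s,i}\in H^k(F)$ be dual classes. For each component $C$ of $U_s$, some nonzero combination $\eta_C$ of $\eta_{s,0},\dots,\eta_{s,b}$ vanishes on $F_C$. On $\Lambda$ form the local system
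\[
 \mathcal E_s=\operatorname{cone}\Bigl(\bigoplus_CK\xrightarrow{(1,\ \tau(\eta_C))}K\oplus\bigoplus_CK[k-1]\Bigr),
\]
and let $\epsilon_s\in H^0(\Lambda;\mathcal E_s)$ come from the summand $K$ of the target.

By construction $\epsilon_s$ factors through every $\tau(\eta_C)$. It therefore vanishes on $\Lambda^a\cap\ev^{-1}(U_s)$. Thus $\epsilon_0\cdots\epsilon_n$ vanishes on $\Lambda^a$, and hence on $\Lambda$ by the choice of $a$.

Let $B_s\to\Omega$ be the wedge of the supports of the $u_{s,i}$. On $B_s$ the class $\epsilon_s$ is nonzero. Indeed its vanishing would give scalars $a_C$ with $\sum a_C=1$ and $a_C\tau(\eta_C)|_{B_s}=0$ for all $C$. Transgressions are additive under concatenation. So the product map $B_0\times\dots\times B_n\to\Omega$ pulls $\epsilon_0\cdots\epsilon_n$ back to the cross product of these nonzero classes. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:integral}
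For some $N$, the module $H_*(F;\Z[1/N])$ is finitely generated. Let $f$ be the top degree of $H_*(F;\Q)$. Then $f>0$, and $H^*(\Gamma;\Q\Gamma)$ is one dimensional, in degree $n-f$.
\end{lemma}
\begin{proof}
\emph{Finite generation.}
Let $R\subset\Q$ be a subring, and suppose that $H_i(\Omega;R)$ is finitely generated over $R$ for $i<j$. Then $C_*(F;\tau_{<j}\mathcal A)$ is a perfect $R\Gamma$-complex. By Lemma~\ref{lem:zero}, $C_*(F;\mathcal A)=C_*(\Lambda)$ has finite type over $R\Gamma$. So does $C_*(F;\tau_{\ge j}\mathcal A)$. Its lowest homology $H=H_j(\Omega;R)$ is therefore finitely generated over $R\Gamma$.

By Lemma~\ref{lem:finite}, $H\otimes\Q$ is finite dimensional. After inverting finitely many denominators, $H/\mathrm{torsion}$ is a finitely generated free $R$-module, hence finitely presented over $R\Gamma$. The torsion is then finitely generated over $R\Gamma$ and has bounded exponent. Invert that exponent. Induction up to $j=n$, and the Serre spectral sequence, prove the first assertion.

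\emph{Duality.}
Suppose that $H_*(F;R)$ is finitely generated, and put $\mathcal D=\RHom_\Gamma(R,R\Gamma)$. The diagonal action on $C^*(F)\otimes R\Gamma$ can be untwisted, so Poincar\'e duality gives
\[
 C_*(F)[-n]\simeq\RHom_\Gamma(C_*(F),R\Gamma)\simeq\mathcal D\otimes C^*(F).
\]
Thus $\mathcal D$ is perfect over $R$ and has rank one over every residue field. Hence $\mathcal D\simeq R[-d]$, and the top degree of $H_*(F)$ is $n-d$ over each of these fields. The case $R=\Q$ gives the last assertion.

If $f=0$, run the induction with $R=\Z$. For $j>0$ the group $H$ is torsion, has bounded exponent, and has finite reductions by Lemma~\ref{lem:finite}. So it is finite. Duality over $\Z$ now gives $d=n$ and shows that $F$ is acyclic, which was excluded.
\end{proof}

The complex $F_0$ is now obtained by attaching finitely many cells.

\subsection{A single generator}

\begin{lemma}\label{lem:monogenic}
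The algebra $H^*(F;\Q)$ has one generator.
\end{lemma}
\begin{proof}
Suppose not. We show that the $p$th powers of many based classes survive in a homology theory with bounded Betti numbers.

\emph{The classes.}
By~\cite{VPS} the minimal model of $F_0$ has at least two odd generators. Let $y_1,y_2$ be the first two. Kill the even generators which precede $y_2$, in order, by sphere bundles whose Euler classes are nonzero multiples of them. This gives a bundle $\pi:\widehat F\to F_0$ whose fibre $\Phi$ is a closed oriented manifold and rationally a product of odd spheres. Put $e=\dim\Phi$.

The differentials of $y_1,y_2$ lie in the ideal of the killed generators. So multiples of $y_1,y_2$ define a map from $\widehat F$ to a product of two odd spheres. Choose dual spherical classes $u_1,u_2\in H_*(\Omega\widehat F)$ and project them to $\Omega F_0$. The connecting map $\Omega F_0\to\Phi$ is onto on rational homotopy. Hence a product $v\in H_e(\Omega F_0)$ of spherical classes maps to a nonzero multiple of $[\Phi]$.

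Work over $\Fp$, where $p>n$ is large enough to avoid all these multiples, $N$, and the $|\Gamma_i|$. Pass to a finite cover such that $\Gamma$ fixes $v,u_1,u_2\in H_*(\Omega)$. The classes $w=vu_1^\alpha u_2^\beta$ are then invariant.

For $x,y\in F$ let $W(x,y)$ be the truncation $\tau_{\le e}$ of the chains on the space of paths from $x$ to $y$. It has finite rank. Define a local system with $C_p$-action on $M$ by
\[
 \mathcal K_x=C_*\Bigl(\Lambda;\bigotimes_{i\in\Z/p}W(x,\gamma(i/p))\Bigr).
\]
Concatenation gives an equivariant map $\mathcal A^{\otimes p}\to\mathcal K$. Write $S_j(-)=H^{-j}(M;-)$. Up to a shift, $S_*(\mathcal K)$ is the homology of $Y$ with coefficients of finite rank, trivial near each critical circle in $\Lambda$. Its Betti numbers are therefore bounded. By the Gysin sequence,
\begin{equation}\label{eq:kernel}
 \dim\ker\bigl(U^n\text{ on }S_j(\mathcal K_{hC_p})\bigr)\quad\text{is bounded in }j.
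\end{equation}

\emph{Extension of powers.}
Let $w\in H_j(\Omega)$ be invariant. Pull $\tau_{\ge j}\mathcal A\to H_j(\mathcal A)[j]$ back along $w$. This gives $\mathcal W\to\Fp[j]$, with fibre $\mathcal W'$ in degrees greater than $j$. Put $\mathcal T=\mathcal W^{\otimes p}/\mathcal W'^{\otimes p}$. Filtering by the number of factors $\mathcal W'$ shows that the fibre of $\mathcal T\to\Fp[pj]$ is built from induced $C_p$-objects. Thus the Tate construction $\mathcal T^{tC_p}$ is the constant system $\Fp[pj]^{tC_p}$.

The boundary map $\mathcal T^{tC_p}[-1]\to\mathcal T_{hC_p}$ now supplies an element of $S_{pj}(\mathcal T_{hC_p})$ with stalk $w^{\otimes p}$. It lifts to $(\mathcal W^{\otimes p})_{hC_p}$, because $\mathcal W'^{\otimes p}$ starts in degree $pj+p$ and $p>n$. The lift is killed by $U^n$ for degree reasons. So $w^{\otimes p}$ is the stalk of an element of the kernel in~\eqref{eq:kernel}.

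\emph{Independence of powers.}
This concerns a single stalk, so we may replace $F$ by $F_0$. Let $\mathcal O=\Fp[z_1,z_2]$ with $|z_i|=|u_i|$. The map to the two spheres gives a local system of free rank-one $\mathcal O$-modules on $\widehat F$, on which $u_i$ acts by a unit times $z_i$. Its fibrewise chains form a system $\mathcal E$ of perfect $\mathcal O$-modules on $F_0$.

The system $\pi_*\Fp[e]$ lies in degrees $0,\dots,e$ and acts on $\mathcal E$ by cap product. Its top cohomology class at $x$ therefore determines a map $W(x,-)\to\operatorname{End}(\mathcal E)[e]$. The unit goes to a rank-one operator $P$: intersect with a point of $\Phi$, then include that point. Compose these operators cyclically with the holonomies of the $p$ arcs of a loop, and take the trace. This defines an invariant map $\mathcal K_x\to\mathcal O[pe]$. For $w=vu_1^\alpha u_2^\beta$ its value on $w^{\otimes p}$ is
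\[
 \operatorname{tr}\bigl((Pw)^p\bigr)=\text{unit}\cdot z_1^{p\alpha}z_2^{p\beta}.
\]
These powers are therefore independent in $H_*((\mathcal K_x)_{hC_p})$. The number of them in a single degree is unbounded, contradicting~\eqref{eq:kernel}.
\end{proof}

\section{The loop product and an obstruction to perfection}\label{sec:obstruction}

From now on $\Gamma$ has an infinite linear image. The main result of this section is Proposition~\ref{prop:obstruction}.

\subsection{The choice of a prime and a cover}\label{subsec:prime}

Put $k=|x|$. Let $\nu=k-1$ if $k$ is odd and $\nu=k(m+1)-2$ if $k$ is even. The rational homotopy of $F$ has rank one in degrees $k$ and $\nu+1$ and vanishes elsewhere. For large $p$ there is no $p$-torsion in $\pi_*(F)$ or $H_*(\Lambda)$ in any prescribed range of degrees. Moreover $\Omega$ is $p$-equivalent to $\Omega S^{\nu+1}$ if $k$ is odd, and to $S^{k-1}\times\Omega S^{\nu+1}$ if $k$ is even, as one sees from the sphere bundle killing $x$. So $H_\nu(\Omega;\Fp)$ is spanned by a class $u$ with all powers nonzero.

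Cassels's theorem~\cite{Cas} embeds a finitely generated subring of $\mathbb C$ in $\Z_p$ for infinitely many $p$. Take such a large prime. After passing to a finite cover we may assume the following.
\begin{enumerate}
\item A homomorphism $\rho$ from $\Gamma$ to the first congruence subgroup of $GL_r(\Z_p)$ has infinite image $G$.
\item The group $\Gamma$ acts trivially on $H_*(F;\Z/p^2)$ and on $\pi_{\nu+1}(F)/p^2$.
\end{enumerate}
Coefficients are henceforth over $\Fp$. A constant is \emph{uniform} if it is independent of $p$ and of the cover.

\subsection{A periodicity class}

We use the loop product~\cite{CS,GH}, with coefficients in complexes of $\Gamma$-modules. It is graded commutative. It multiplies classes of $(Y^a,Y^{a'})$ and $(Y^b,Y^{b'})$ into $(Y^{a+b},Y^{\max(a+b',a'+b)})$.

Intersection with a fibre $\ev^{-1}(q)$ sends a class of $H_*(Y^b,Y^a;V)$ to its \emph{stalk} in $H_*(\Omega^b,\Omega^a)\otimes H_*(V)$. This operation is multiplicative. The stalks at two points agree after both levels are raised by the length of a round trip between the points.

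Let $\mathcal S$ be the space of sections of $\ev:Y\to M$, and put $P=S^{\nu-1}\cup_{p^2}e^\nu$.

\begin{lemma}\label{lem:theta}
There is a pointed map $P\to\mathcal S$ whose value at a point sends $[P]$ to $u$. Let $\Theta\in H_{n+\nu}(Y)$ be the resulting class. Multiplication by $\Theta$ satisfies $[[\Delta,\Theta],\Theta]=0$, through a homology which adds a bounded length.
\end{lemma}
\begin{proof}
The component of $\operatorname{Map}_*(P,\Omega)$ given by a generator is invariant under $\Gamma$ and is $n$-connected. Obstruction theory over $M$ gives the map.

Multiplication by $\Theta$ inserts this family at the initial point of a loop, and $[\Delta,\Theta]$ inserts it at a moving time. Two insertions commute while their times differ. As in the proof of the BV relation~\cite{CS}, the double commutator is therefore insertion of the Browder bracket of $[P]$ with itself in $\mathcal S$. That bracket factors through a map $S^1\wedge P\wedge P\to\mathcal S$. This map is null, since $\pi_i(\mathcal S)_{(p)}=0$ for $\nu<i\le2\nu+1$. Only compact families of sections are used, so the added length is bounded.
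\end{proof}

\begin{lemma}\label{lem:levels}
There are $\mu=\nu/\sigma_i$ for some $i$, a uniform constant $C_1$, and a constant $C_0$ with the following properties. For large $j$, the class $\Theta^j$ comes from a class $\theta_j\in H_*(Y^{j\mu+C_1})$. For no $j$ does $u^j$ come from $H_*(\Omega^{j\mu-C_0})$.
\end{lemma}
\begin{proof}
The class $\Theta^j$ has stalk $u^j\ne0$. Its minimax level $a_j$ is subadditive, so $a_j/j$ has a limit $\mu$. Also $|\sigma_ia_j-n-j\nu|\le3n$ for some $i$. This slope is independent of $j$ for large $j$, which proves the first assertion.

Suppose that $u^j$ is represented below level $b$. Triangulate $M$, with $(n-1)$-skeleton $\Sigma$. Over each top cell, $\Theta^j$ is the product of the cell with $u^j$. Hence it has a representative whose loops have length less than $b+C_0$, except for some loops based on $\Sigma$. Here $C_0$ accounts for connecting paths. Let $B$ bound all its lengths.

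Move $m$ copies of this cycle by small generic isotopies of $M$, absorbing the cost in $C_0$ and $B$. No $n+1$ of the moved skeleta meet. A loop in the product of the copies therefore has at most $n$ long factors. Thus $a_{mj}\le m(b+C_0)+nB$. Letting $m\to\infty$ gives $j\mu\le b+C_0$, and we enlarge $C_0$ slightly.
\end{proof}

We also need a class whose rotation has nonzero stalk. A local system $W$ on $M$ is pulled back to $X$ and $Z$ by the second projection. With $V=C_*(F;W)$ we have $H_*(X^b,X^a;W)=H_*(Y^b,Y^a;V)$.

\begin{lemma}\label{lem:dilation}
There are a system $W$ of finite rank, in uniformly bounded degrees, and $\xi\in H_n(Y;V)$ such that the stalk of $\Delta\xi$ has a nonzero component in $H_0(\Omega)\otimes H_*(V)$.
\end{lemma}
\begin{proof}
Let $\omega=x^m\in H^f(F)$. In the Sullivan model of $\Lambda$, the class $\tau(\omega)=mx^{m-1}\bar x$ is nonzero. Doubling of loops acts by $2^i$ on words with $i$ barred generators. The eigenvalue $2$ occurs in cohomology only in degrees at most $f+\nu$. For large $p$ these facts persist modulo $p$ through degree $J=f+\nu+n+1$.

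Let $\mathcal C$ be the system of chains on the fibres $\Lambda$ of $X\to M$. Let $\mathcal C_1$ be the summand of $\tau_{\le J}\mathcal C$ with generalized eigenvalue $2$. Its inclusion lifts to $\mathcal C$, since $\dim M=n$. Put $W=\mathcal C_1^\vee$, and let $\xi$ be Poincar\'e dual to the resulting section of $\mathcal C\otimes W$.

Consider $z=\ev_*\Delta\xi\in H_*(Z;W)$. Since $\tau(\omega)$ is nonzero on $\mathcal C_1$, the intersection of $z$ with a fibre of the second projection pairs with $\omega$ to a nonzero vector of $H_*(W_q)$. This vector remains nonzero in $H_*(V)$, because $W$ is trivial on $F$.

The Gysin images of $\omega$ from the fibres of the two projections both generate $H^{n+f}(Z;\Fp\Gamma)\cong\Fp$. Cap them with $z$ and project $H_*(F\times F;W)$ to $H_*(V)$. The results agree up to a unit. So the intersection of $z$ with a fibre of the first projection is nonzero, as claimed.
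\end{proof}

\subsection{Perfect windows}

An interval $(a,b)$ of levels is a \emph{window}. It is \emph{$p$-free} if it contains no event $m\ell_i$ with $p\mid m$. It is \emph{perfect} if it is $p$-free and the connecting maps of all triples of its sublevels vanish in $H_*^{S^1}(-;V\otimes\Fp G)$.

Near a critical circle the Borel construction of $Y$ has finite fundamental group, and $G$ is torsion free. So the local groups for $V\otimes\Fp G$ are the free $\Fp G$-modules on those for $V$. Induction over the events shows that, for a perfect window,
\begin{equation}\label{eq:lift}
 H_*^{S^1}(Y^b,Y^a;V\otimes\Fp G)\longrightarrow H_*^{S^1}(Y^b,Y^a;V)\quad\text{is onto.}
\end{equation}

\begin{proposition}\label{prop:obstruction}
There is a uniform $T$ such that $(a,a+T)$ is not perfect for any sufficiently large $a$.
\end{proposition}
\begin{proof}
\emph{A class with non-nilpotent stalk.}
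By Lemma~\ref{lem:zero}, $\xi$ is represented below a uniform level. Thus
\[
 y=\Delta(\theta_j\xi)\in H_*(Y^c;V),\qquad c=j\mu+C_2,
\]
with $C_2$ uniform. Its image in $H_*(Y;V)$ is $\Theta^j\Delta\xi+j\Theta^{j-1}[\Delta,\Theta]\xi$. Choose a homogeneous functional $\lambda$ on $H_*(V)$ which sends the stalk of $\Delta\xi$ to $1$. It sends the stalk of $y$ to a representative of $(1+sj)u^j$, for some $s\in\Fp$. This is nonzero for one of any two consecutive values of $j$. It suffices to find a uniform $g$ such that $(c-g,c)$ is not perfect for such large $j$.

\emph{Splitting on a finite cover.}
Suppose it is perfect. The operator $\Delta$ factors through equivariant homology. By~\eqref{eq:lift}, the image of $y$ in $H_*(Y^c,Y^{c-g};V)$ lifts to a relative cycle on the $G$-cover. This cycle has compact support.

For a finite quotient $G'$ of $G$, with covers $M'$ and $Y'$, the pullback $y'$ of $y$ is the sum of the $G'$-translates of the projected cycle. Fix $q\in M'$. Let $\alpha$ be the sum of those translates with a base point within distance one of $q$, and let $\beta$ be the sum of the others. The number of terms in $\alpha$ is bounded independently of $G'$. Since $G$ is infinite and residually finite, we can choose $G'$ and a point $q'\in M'$ away from all base points of $\alpha$. Then $y'=\alpha+\beta$, the stalk of $\beta$ at $q$ is zero, and the stalk of $\alpha$ at $q'$ is zero. Let $R$ be the length of a round trip between these points.

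\emph{Widening the window.}
Fix $m$, and multiply by the pullback of $\theta_J$. Put $t=(j+J)\mu+C_1+C_2$. The products lie in $H_e(Y'^t,Y'^{t-g};V)$, where $e-(j+J)\nu$ is uniformly bounded.

For a sufficiently large uniform $g$, no circle of slope $\nu/\mu$ below level $t-g$ contributes in degree $e$ or $e-1$. For large $J$, neither does a circle of another slope with length in $[t-mg,t]$. So the products lift uniquely to classes $\alpha_J,\beta_J\in H_e(Y'^t,Y'^{t-mg};V)$. Their sum is the image of the absolute class $\theta_Jy'$.

\emph{Taking powers.}
The stalk of $\beta_J$ at $q$ comes from $(\Omega^{t-g},\Omega^{t-mg})$. Hence the stalk of $\beta_J^m$ at $q$ is zero in $(\Omega^{mt},\Omega^{mt-mg})$. The same holds for $\alpha_J^m$ at $q'$, and therefore at $q$ after raising the levels by $R$.

By commutativity every term of $(\alpha_J+\beta_J)^{2m}$ has one of these powers as a factor. Apply $\lambda^{\otimes2m}$ to the stalk at $q$. We find that $u^{2m(j+J)}$ is represented below
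\[
 2mt-mg+R=2m(j+J)\mu-m\bigl(g-2C_1-2C_2\bigr)+R .
\]
Take $g>2C_1+2C_2$. The number $R$ was fixed before $m$, so for large $m$ this contradicts Lemma~\ref{lem:levels}.
\end{proof}

\section{Perfect windows for a generator of even degree}\label{sec:even}

For a bounded measurable function $\psi$ let $\mean(\psi)$ be the limit of $(\log A)^{-1}\int_1^A\psi(a)\,da/a$ along a fixed ultrafilter tending to infinity. This mean is invariant under translations and dilations. Sequences are regarded as step functions, and ``almost every'' refers to $\mean$. This section and the next prove the following.

\begin{proposition}\label{prop:perfect}
For every $T$ and almost every $a$, the window $(a,a+T)$ is perfect if it is $p$-free.
\end{proposition}

\subsection{A criterion over a skew field}

Let $\mathcal G$ be the first congruence subgroup of $GL_{r+2}(\Z_p)$. It is a uniform pro-$p$ group, so $\Fp[[\mathcal G]]$ is a Noetherian domain~\cite[Corollary~7.25]{DDMS}. Thus $\Fp\mathcal G$ embeds in a skew field $\D$.

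Consider a homomorphism $\pi_1(Y)\to\mathcal G$ which is a block sum of $\rho$ and a representation of rank two. Unless another is specified, the second block is trivial. The resulting system $\D$ is $S^1$-equivariant, since the action has fixed points. Cohomology of $X$ will be taken with coefficients $W^\vee\otimes\D$, and dimensions over $\D$.

\begin{lemma}\label{lem:criterion}
Let $(a,b)$ be $p$-free and let $0\le A\le a$. Suppose that, for all $c\in(a,b)$, every $U$-torsion class of $H^*_{S^1}(X^c,X^A)$ extends to $(X^b,X^A)$. Then $\dim H^*_{S^1}(X^b,X^a)$ is the sum of the local dimensions. This equality implies that the window is perfect.
\end{lemma}
\begin{proof}
By localization every class of $H^*_{S^1}(X^c,X^a)$ is torsion. Its image relative to $X^A$ extends to $X^b$. The extension vanishes on $X^a$, so it lifts to $(X^b,X^a)$. The lift restricts to the given class up to a coboundary from $(X^a,X^A)$, which also extends. Thus $H^*_{S^1}(X^b,X^a)\to H^*_{S^1}(X^c,X^a)$ is onto for all $c$. This proves the equality.

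Dually, the homology spectral sequence of the events degenerates over $\D$. Let $R\subset\D$ be the group algebra of the image of $\pi_1(Y)$. The local groups over $R$ are free, so they inject into those over $\D$ and surject onto those over $\Fp G$. The spectral sequence therefore degenerates over $R$, and then over $\Fp G$.
\end{proof}

The first half of this proof uses only exact sequences. We shall also apply it to twisted and truncated theories.

To pass from levels to windows, let $\mathcal B$ be a union of intervals between consecutive events. By Weyl's equidistribution theorem, pairs of distinct events at distance less than $\delta$ have density tending to zero with $\delta$. Therefore
\begin{equation}\label{eq:gaps}
 \mean\{a:(a,a+T)\cap\mathcal B\ne\varnothing\}\le o_\delta(1)+(1+T/\delta)\,\mean(\mathcal B),
\end{equation}
where $o_\delta(1)$ does not depend on $\mathcal B$.

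\subsection{Twisted coefficients}

\begin{proof}[Proof of Proposition~\ref{prop:perfect} for even $k$]
We construct equivariant rank-one systems $\mathcal L_s$, $s\ge0$, over graded skew fields, to be used in place of $\D$. After inverting $U$, the restriction of $\mathcal L_s$ to the $C_p$-fixed set will be a scalar extension of $\mathcal L_{s+1}$.

\emph{The case $k=2$.}
Here $\pi_1(Y)=\pi_2(M)\rtimes\Gamma$, and $\Gamma$ acts on $\pi_2(M)_{(p)}=\Z_{(p)}$ by a character $\chi$. Let $\mathcal L_s$ be $\D$ with monodromy
\[
 (w,\gamma)\longmapsto\rho(\gamma)\oplus\begin{pmatrix}\chi(\gamma)&p^{s+1}w\\0&1\end{pmatrix}.
\]
Iteration multiplies $w$ by $p$, as required.

\emph{The case $k\ge4$.}
We use line bundles over commutative ring spectra~\cite{ABGHR}. Put $R_0=H\Fp^{tS^1}$ and $R_{s+1}=R_s^{tS^1}$. Define $R_s$-algebras $S_s$ in the same way from $H\D$. Each $\pi_*S_s$ is an evenly graded skew field.

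The diagonal is a section of $Z\to M$, so a generator of $H^k(F;\Z/p^2)$ extends to $Z$. The Moore spectrum $S^k/p^2$ agrees with an Eilenberg--Mac\,Lane spectrum through dimension $2n$ when $p$ is large. We obtain stable maps
\[
 Z\longrightarrow S^k/p^2\longrightarrow S^k/p,
\]
the second of degree one on the bottom cell and degree $p$ on the top cell.

An element $z\in\pi_{k-2}R_s$ extends to $S^k/p\to\Sigma^2gl_1R_s$. Since $p$ kills the higher homotopy of the target, the composite from $S^k/p^2$ depends only on $z$. Thus $z$ gives a map $Z\to B^2GL_1R_s$. A point of $X$ is a loop in $Z$. Integration over the circle gives an $S^1$-invariant map $X\to BGL_1R_s$, and so an equivariant line bundle $\mathcal L(z)$.

Its restriction to the fixed set, with the $C_p$-action, is induced by a map of spectra
\[
 \operatorname{Map}(S^1,S^k/p)=S^k/p\vee S^{k-1}/p\longrightarrow(\Sigma gl_1R_s)^{BC_p}.
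\]
The first summand consists of constant loops. Its bottom cell gives an element coming from $\pi_{k-1}R_s^{hS^1}=0$. The bottom cell of the second summand gives an element $z'$ of $\pi_{k-2}R_s^{hC_p}=\pi_{k-2}R_s^{hS^1}$. Again these elements determine the composite from $S^k/p^2$. So the restriction is $\mathcal L(z')$, with scalars extended to $R_s^{hC_p}$. Start with a unit $z_0$, let $z_{s+1}$ be the image of $z_s'$, and put $\mathcal L_s=\mathcal L(z_s)\otimes S_s$.

\emph{Boundedness.}
In either case let $d_s(a)=\dim H^*(X^a;W^\vee\otimes\mathcal L_s)$. On $\Omega$ the twist is multiplicative, so twisted homology is a module over a twisted Pontryagin ring. The twisted homology of the bottom sphere $S^{k-1}\to\Omega$ is zero. Hence the unit dies at a finite level, and all twisted classes of $\Omega^a$ die after a fixed increase of $a$.

The map $X\to Z$ has fibre $\Omega$. Cover $Z$ by $2n+1$ open sets such that the components of all intersections are small and contractible. Over each component the sublevels agree with those of $\Omega$ up to a common bounded shift. The Mayer--Vietoris sequence gives $C$ such that restriction from $X^{a+C}$ to $X^a$ is zero. Thus $d_0(a)$ is at most the sum of the local dimensions in $(a,a+C)$, which is bounded.

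\emph{Comparison of $a$ and $pa$.}
Let $t_s(a)$ be the number of cyclic $U$-torsion summands in the equivariant cohomology of $X^a$. By localization at the $C_p$-fixed set, the free rank at level $pa$ is $d_{s+1}(a)$. The Gysin sequence gives
\[
 d_s(pa)=d_{s+1}(a)+2t_s(pa).
\]
So all $d_s$ are bounded, and $2\sum_s\mean(t_s)\le\mean(d_0)$. In particular $\mean(t_s)\to0$.

Suppose that $t_s=0$ throughout a $p$-free window. Lemma~\ref{lem:criterion} with $A=0$ gives the equality of dimensions for $\mathcal L_s$. For $k=2$ this proves perfection. For $k\ge4$ the twist is trivial near each critical set in the window, because the Borel construction of $X$ there has only even cohomology modulo $p$. By the Atiyah--Hirzebruch spectral sequence, twisting cannot increase the dimension for the window. The equality therefore holds over $\D$, and the window is perfect. Apply~\eqref{eq:gaps} to $\{t_s>0\}$, and let $s\to\infty$ and then $\delta\to0$.
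\end{proof}

\section{Perfect windows for a generator of odd degree}\label{sec:odd}

Now $k=\nu+1$ is odd, and the preceding twist is unavailable. We treat one slope $\sigma>0$ at a time. An operator $L$ selects half of the cohomology of that slope. The count to be compared at $a$ and $pa$ is the total dimension minus twice the dimension of this half. Constants $C$ may depend on $p$ and may change from line to line.

\subsection{Cohomology of one slope}

For large $a$ and $b-a=O(\sqrt a)$, the cohomology of $(X^b,X^a)$ lies in widely separated bands of degrees, one for each slope. Truncate the cochain complex, with its circle action, to the band of $\sigma$. Let $H(b,a)$ be its cohomology and $E(b,a)$ its equivariant cohomology. Both have exact sequences of triples.

The group $H(b,a)$ lies in degrees $[\sigma a-C,\sigma b+C]$. In the \emph{interior} degrees $j\in[\sigma a+C,\sigma b-C]$ it is canonically independent of the endpoints. We then write $\bH^j$. These groups have bounded dimension.

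The module $E(b,a)$ is a finite sum of cyclic $\D[U]$-modules, called \emph{towers}. By the Gysin sequence, $E/UE$ embeds in $H$. An infinite tower starting in degree $l$ contributes one class to $H$, in degree $l$. A tower of finite length $s$ contributes classes in degrees $l$ and $l+2s-1$. In interior degrees, the number of towers of length one starting in degree $l$ is
\[
 r_l=\operatorname{rank}(\Delta:\bH^{l+1}\to\bH^l).
\]

\begin{lemma}\label{lem:frobenius}
Restriction to the fixed set induces a natural isomorphism
\[
 \phi:E(pb,pa)[U^{-1}]\longrightarrow H(b,a)[U^{\pm1}].
\]
\end{lemma}
\begin{proof}
First do not truncate. The action of $S^1/C_p$ gives an operator $\partial$ on $C_p$-equivariant cohomology. Its kernel and image are both the $S^1$-equivariant cohomology. On the fixed set it is $\partial/\partial v-\Delta$, for a suitable generator $v\in H^1(BC_p)$. An $S^1$-equivariant class $\zeta$ therefore restricts to $(1+v\Delta)\phi\zeta$, which defines $\phi$. The localization theorem makes $\phi$ an isomorphism after inverting $U$.

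Restrict $\phi$ to the truncation consisting of the bands of slope at most $\sigma$, and project its target to the same bands. This composite is an isomorphism for each critical circle, and hence for every pair. The same holds for slopes less than $\sigma$. Thus the quotient of the two truncations is identified with the classes of the larger whose image has no component of smaller slope. Taking the component of slope $\sigma$ gives the lemma.
\end{proof}

Extend a generator of $H^k(F)$ to $Z$, using the diagonal section, and let $h\in H^k(X)$ be its pullback by evaluation. Put $\tau=\Delta(h)$, normalized by $\langle\tau,u\rangle=1$. We let $\Theta$ act on cohomology by pullback under insertion and slant product with $[P]$. Insertion adds a bounded length, so it acts on $\bH$. Put $L=[\Theta,\Delta]$, an operator of degree $-k$.

\begin{lemma}\label{lem:operators}
On $\bH$ the graded commutators satisfy
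\[
 [\Delta,h]=\tau,\qquad[\Theta,\Delta]=L,\qquad[\Theta,\tau]=[L,h]=1,
\]
and all other graded commutators of these five operators vanish. For some $C'$ there is a natural $\D[U]$-linear map
\[
 L_p:E(pb+pC',pa+pC')\longrightarrow E(pb,pa)
\]
of degree $-p\nu-1$. Up to units, $\phi L_p=L\phi$, and $L_p$ reduces modulo $U$ to $\Theta^{p-1}L$ in interior degrees.
\end{lemma}
\begin{proof}
The operator $\Delta$ is a derivation of square zero. Insertion preserves the initial point, so $[\Theta,h]=0$. Transgression is additive and $[P]$ is primitive, so $[\Theta,\tau]=1$. Lemma~\ref{lem:theta} gives $[L,\Theta]=0$. The other relations, including $L^2=0$, follow from the Jacobi identity and commutativity of the cup product.

Insertion at the $p$ times $i/p$ is a $C_p$-equivariant map $P^p\times X\to X$. Pull back and take the slant product with the invariant cycle $[P]^{\otimes p}$. This gives an operator $\Theta^{(p)}$ on $C_p$-equivariant cohomology. Define $L_p=\partial\Theta^{(p)}$.

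All Steenrod operations of positive degree vanish on $P$; for the Bockstein this is why we used $p^2$. In Tate homology $[P]^{\otimes p}$ is therefore a unit times the class of the diagonal copy of $P$. On the fixed set, diagonal insertion is the iterate of a single insertion. So $\Theta^{(p)}$ restricts to a unit times $\Theta$, and
\[
 (\partial/\partial v-\Delta)\,\Theta\,(1+v\Delta)\phi\zeta\equiv L\phi\zeta\pmod v.
\]
All these maps respect the bands.

The reduction of $L_p$ is given by rotating the $p$ insertion times through $1/p$. As a loop of unordered configurations, this is homotopic to moving only the last time around the circle until it lies just before the first. It differs from $\Theta^{p-1}L$ by passing that insertion through the other $p-1$. The difference is a multiple of $\Theta^{p-2}$ times the Browder bracket, which vanishes by the proof of Lemma~\ref{lem:theta}.
\end{proof}

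Put $\bQ=\ker L=\im L$ and $q_j=\dim\bQ^j$, and let $\bar q=\mean(q_j)$. The relation $[L,h]=1$ gives
\begin{equation}\label{eq:half}
 \bH=\bQ\oplus h\bQ,\qquad\dim\bH^j=q_j+q_{j-k}.
\end{equation}
Divide the large levels into consecutive intervals $[A,A']$ with $A'-A\sim\sqrt A$. For each of them put
\[
 E=E(pA',pA),\qquad E^\flat=E(pA'+pC',pA+pC').
\]

\begin{lemma}\label{lem:density}
The finite towers of length at least two in the modules $E$ and $E^\flat$ have mean density zero. Moreover $\mean(r_l)=(1-1/p)\bar q$, and in almost every degree
\[
 \bQ=\im\Delta+\Theta^{p-1}L(\ker\Delta).
\]
\end{lemma}
\begin{proof}
The operator $\Delta'=\Delta-\tau L$ has square zero and commutes with all five operators. Put $\overline{\bQ}=H(\bQ,\Delta')$. By~\eqref{eq:half}, the $\Delta$-homology of $\bH$ consists of the kernel and cokernel of $\tau$ on $\overline{\bQ}$. These have equal mean dimensions.

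If $\tau z=0$, then $\tau\Theta^iz=-i\Theta^{i-1}z$. So the spaces $\Theta^i\ker\tau$, for $0\le i<p$, are independent copies of $\ker\tau$. Hence
\[
 p\,\mean(\dim H(\bH,\Delta))\le2\,\mean(\dim\overline{\bQ})\le2\bar q.
\]
On the other hand, each infinite tower of $E$ contributes one class to $\Delta$-homology, and each finite tower of length at least two contributes two. By Lemma~\ref{lem:frobenius} there are $\dim H(A',A)$ infinite towers, spread over $p$ times as many degrees. They alone contribute $2\bar q$ to the left side.

Thus equality holds throughout, and the long finite towers have density zero. The same count applies to $E^\flat$. In almost every degree we get $\Delta'=0$ and $\bQ=\bigoplus_{i<p}\Theta^i(\bQ\cap\ker\tau)$. There $\im\Delta=\tau\bQ$ is the sum of the terms with $i<p-1$, and $L(\ker\Delta)=\bQ\cap\ker\tau$. The remaining assertions follow.
\end{proof}

\subsection{A bounded count and its comparison}

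For a large level $a$, choose an integer $i\le\sigma a-C$ and a level $a_0\le i/\sigma-C$ with $a-a_0=O(\sqrt a)$. Let $N^j(a)$ be the rank of the restriction $\bQ^j\to H^j(a,a_0)$. Define
\[
 e(a)=\sum_{j\ge i}\bigl(\dim H^j(a,a_0)-2N^j(a)\bigr)-(q_{i-k}+\dots+q_{i-1}).
\]
By~\eqref{eq:half} this is independent of the choices. Taking $i$ close to $\sigma a$ shows that $e$ is bounded.

\begin{proof}[Proof of Proposition~\ref{prop:perfect} for odd $k$]
Let $a\in[A+C,A'-C]$; the omitted levels have mean zero. Put $\epsilon(a)=1$ if some torsion class of $E(pa,pA)$ does not extend to $E$, and $\epsilon(a)=0$ otherwise. We show that $\mean(\epsilon)=0$.

Write $H=H(A',A)$ and $H_+=H(pA',pA)$. Take $i=\lceil\sigma A\rceil+C$. Let $Q\subset H$ be zero below degree $i$, equal to $\bQ$ in degrees from $i$ to $\sigma A'-C$, and equal to $H$ above that range. Put
\[
 E'=\{\zeta\in E:\phi\zeta\in Q[U^{\pm1}]\},\qquad
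 \kappa=\dim H^{<i}+q_{i-k}+\dots+q_{i-1}.
\]
The module $E'$ is a direct summand of $E$ containing the torsion. Let $Q_+\subset H_+$ be its reduction modulo $U$.

\emph{Step 1: the rank inequality.}
Let $d$ and $d_+$ be the dimensions of $H(a,A)$ and $H(pa,pA)$. Let $N$ and $N_+$ be the ranks of the maps from $Q$ and $Q_+$ to these groups. Then $d-2N=e(a)+\kappa$.

The module $E(pa,pA)$ has rank $d$ and $(d+d_+)/2$ towers. Its quotient by the image of $E'$ has $(d+d_+)/2-N_+$ towers and rank at least $d-N$. If this quotient is free, then $\epsilon(a)=0$. Therefore
\begin{equation}\label{eq:rank}
 d_+-2N_+\ge e(a)+\kappa+2\epsilon(a).
\end{equation}

\emph{Step 2: $Q_+$ contains $\bQ$ in almost every degree.}
The reductions of torsion classes include $\im\Delta$. By Lemma~\ref{lem:density}, in almost every degree all of $\ker\Delta$ lifts to $E^\flat$.

A class $\zeta\in E^\flat$ satisfies $L_p\zeta\in E'$ if $L\phi\zeta$ has no component below degree $i$. This condition defines a direct summand of bounded corank. So it can be imposed on the lifts outside a bounded number of degrees in each interval. Lemmas~\ref{lem:operators} and~\ref{lem:density} now give the assertion.

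\emph{Step 3: counting the low degrees.}
Put $j=\lfloor\sigma pa\rfloor-C$. Set $U=1$ in the target of $\phi$, and let
\[
 \Fil_l=\phi(E^{\le l})\subset H,\qquad g(l)=\dim(\Fil_l\cap Q).
\]
Then $\dim\Fil_l$ and $g(l)$ count the infinite towers of $E$ and $E'$ which start in degree at most $l$. Every finite tower lies in $E'$. Counting the contributions of the towers gives
\begin{equation}\label{eq:low}
 \sum_{l\le j}\bigl(2\dim Q_+^l-\dim H_+^l\bigr)\ge r_j+2g(j)-\dim\Fil_j.
\end{equation}
We claim that
\begin{equation}\label{eq:balance}
 \dim\Fil_j-g(j)\le\kappa+g(j-p\nu-1).
\end{equation}

The space $\Fil_j\cap H^{\ge i}$ has codimension at most $\dim H^{<i}$ in $\Fil_j$. Write an element of it as $\phi\zeta$ with $\zeta\in E^j\oplus E^{j-1}$. Our constants can be chosen so that some level $A_1$ is well above $A+C'$ and well below $i/\sigma$. The restriction of $\zeta$ to $E(pA_1,pA)$ is torsion. It is zero, because that module has no torsion in such high degrees. Also $\zeta$ extends to level $pA'+pC'$ for degree reasons. Thus $\zeta$ comes from $E(pA'+pC',pA_1)$. It gives a class $\zeta^\flat\in E^\flat$ such that $\phi\zeta^\flat$ vanishes below degree $i$.

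Choose these lifts linearly. By Lemma~\ref{lem:operators}, $L\phi\zeta^\flat$ lies in $\Fil_{j-p\nu-1}$. It also lies in $\bQ^{i-k}\oplus\dots\oplus\bQ^{i-1}\oplus Q$. If it is zero, then $\phi\zeta\in Q$. Hence
\[
 \dim(\Fil_j\cap H^{\ge i})-g(j)\le g(j-p\nu-1)+q_{i-k}+\dots+q_{i-1},
\]
which proves~\eqref{eq:balance}.

\emph{Step 4: averaging.}
Compute $e(pa)$ starting from degree $j+1$. In degrees at most $j$ the restriction $H_+\to H(pa,pA)$ is an isomorphism. By Step~2, for almost every $a$,
\[
 e(pa)\ge d_+-2N_++\sum_{l\le j}\bigl(2\dim Q_+^l-\dim H_+^l\bigr)-\sum_{l=j-\nu}^jq_l .
\]
Step~2 and Lemma~\ref{lem:density} also give $g(l)-g(l-1)\ge q_l-r_l$ for almost every $l$. Combining this with~\eqref{eq:rank}--\eqref{eq:balance}, we obtain for almost every $a$
\[
 e(pa)-e(a)\ge2\epsilon(a)+r_j+\sum_{l=j-p\nu}^j(q_l-r_l)-\sum_{l=j-\nu}^jq_l .
\]
Both sides are bounded, and the left side has mean zero. The last three terms have total mean
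\[
 \Bigl(1-\frac1p\Bigr)\bar q+\frac{p\nu+1}{p}\,\bar q-(\nu+1)\bar q=0.
\]
Therefore $\mean(\epsilon)=0$.

Do this for each positive slope. By~\eqref{eq:gaps}, almost every window of length $T$ contains no level $pa$ with $\epsilon(a)=1$. If the window is $p$-free, its equivariant cohomology is torsion and is the direct sum of its bands. Lemma~\ref{lem:criterion}, applied to each band, shows that it is perfect.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume~\eqref{eq:finite}. The constant $T$ of Proposition~\ref{prop:obstruction} is uniform, so in Section~\ref{subsec:prime} we may take $p>T\sum_i\ell_i^{-1}$. The set of $a$ for which $(a,a+T)$ is not $p$-free has mean at most $T\sum_i(p\ell_i)^{-1}<1$. Proposition~\ref{prop:perfect} therefore gives perfect windows of length $T$ at arbitrarily large levels. This contradicts Proposition~\ref{prop:obstruction}.
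\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $\Gamma$ is finite, then $F$ is closed and simply connected. By \cite[Theorem~A]{CDZ2} or \cite[Theorem~A]{W}, every Riemannian metric on $F$ has infinitely many closed geodesic images. Their projections give the conclusion. If $\Gamma$ is infinite and linear, apply Theorem~\ref{thm:main}.

Finally, suppose that $\Gamma$ is infinite, $n\le4$, and~\eqref{eq:finite} holds. Since $f\ge2$, Lemma~\ref{lem:integral} shows that $H^*(\Gamma;\Q\Gamma)$ is one dimensional in degree one or two. In the first case $\Gamma$ has two ends and is virtually cyclic. In the second we use Bowditch's theorem~\cite{Bow} that a finitely presented group with $\dim H^2(\Gamma;\Q\Gamma)=1$ is virtually a surface group. In both cases $\Gamma$ is linear, and Theorem~\ref{thm:main} contradicts~\eqref{eq:finite}.
\end{proof}

\end{document}
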